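\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,times}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Computing Maximum and Minimum-Cost Flows\\
Deterministically in Time $m\log^{O(1)}m$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\textit{We give a deterministic algorithm that, on a directed graph with $m$ arcs and integer capacities, costs and demands of absolute value at most $U$, finds an exact minimum-cost flow in time $m\log^{O(1)}(mU)$. In particular, maximum flows and maximum bipartite matchings can be found in nearly-linear time without randomness. The algorithm follows the central path through a recursive chain of combinatorial preconditioners, run as a passive electrical circuit. The preconditioners are never certified to be sparsifiers. They are repaired when they fail, and the energy of the circuit pays for the repairs.}
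\end{abstract}

\section{Introduction}

Network optimization was one of the first reasons to want fast solvers for diagonally dominant systems: each Newton step of an interior point method for minimum-cost flow is a system in a graph Laplacian. Following Vaidya~\cite{Vaidya}, Spielman and Teng~\cite{ST03} solved such systems in time about $m^{1.31}$. They preconditioned a graph by a tree and a few more edges, shrank the preconditioner, and recursed. That algorithm is deterministic. The nearly-linear solver that followed it~\cite{ST04} samples edges at random.

Laplacian solvers led to faster flow algorithms~\cite{DS08,GLP21}, and eventually Chen \emph{et al.}~\cite{CKL22} computed minimum-cost flows in randomized time $m^{1+o(1)}$. Van den Brand \emph{et al.}\ removed the randomness~\cite{B23}, and then obtained the deterministic bound $m\,2^{O(\log^{5/6}m\,\log\log m)}$ for polynomially bounded data~\cite{B24}. Kyng \emph{et al.}~\cite{KMPS26} propose dynamic distance oracles as a route to nearly-linear time. A very recent preprint~\cite{NL26} announces a near-linear time algorithm. We have seen only part of it; as far as we can tell it is randomized, and we do not use it.

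We obtain nearly-linear time deterministically (Theorem~\ref{thm:main}). The exponent of the logarithm is a very large constant, which we have not tried to reduce.

The obstacle is that the known deterministic constructions of sparsifiers and expander decompositions~\cite{CGL20} lose more than a polylogarithmic factor. We avoid them with two ideas.

The first is a recursive path-following method. Level $j+1$ of the recursion is a small model of level $j$ that runs on a faster clock. Each edge stores the error made on it in two states, which act as an inductor and a capacitor. Exchanges between levels conserve energy exactly, however the models are rewired. An edge of a model fails only when one of its states is large, and then that energy leaves the circuit. So failures at fast levels are rare.

The second is a way to repair a model. All that we ask of a model is that potentials change slowly along the edges it omits. When failures open a cut, we choose a matching across the cut but postpone adding it. Until it is added, the matching is protected in the same way as the omitted edges. Each omitted edge is then handled polylogarithmically often, and the number of edges added at fast levels is governed by the number of failures there.

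Several ingredients are borrowed. Lemma~\ref{lem:entropy} is the entropy argument of Khandekar, Khot, Orecchia and Vishnoi~\cite{KKOV07}. Lemma~\ref{lem:monitor} is a lazy variant of the robust cores of Bernstein, Probst Gutenberg and Saranurak~\cite{BGS21}. Our interpolation weights resemble those of Rozho\v{n} \emph{et al.}~\cite{RGH22}. Terminals and the search through nearest terminals follow Thorup and Zwick~\cite{TZ05} and Kyng, Meierhans and Probst Gutenberg~\cite{KMP24}. Projecting broken paths onto the places where they broke comes from~\cite{CKL22}, and taking many short steps on a smaller graph from~\cite{GLP21}.

\subsection{Background and Notation}

Graphs may have parallel edges, and all have the same vertex set. Edges are oriented, but walks and distances ignore the orientation. For potentials $x$, we let $\nabla x(e)=x_{\mathrm{tail}(e)}-x_{\mathrm{head}(e)}$, and we define $\dv$ by $\ip{y}{\nabla x}=\ip{\dv y}{x}$. A walk is identified with the unit flow along it. Given lengths $\ell$, we write $\norm{y}=\sum_e\ell_e|y_e|$. The number of edges of $G$ is $|G|$.

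We set $M=mU$ and assume that it is large. The letter $c$ denotes a quantity $\log^{O(1)}M$ that may change from line to line. We use three deterministic algorithms.
\begin{itemize}
\item \emph{Covers}~\cite{ABCP98}. Given a graph with lengths and $r>0$, one can find in nearly-linear time a family of clusters such that every ball of radius $r$ lies in a cluster, every vertex lies in at most $c_0=O(\log n)$ clusters, and every cluster has a spanning tree of diameter at most $c_0r$.
\item \emph{Even--Shiloach forests}~\cite{ES81}. In an unweighted graph $G$, distances up to $\varrho$ from a set of sources, with shortest paths, can be maintained under deletions of edges and sources in total time $O(\varrho(|G|+n))$.
\item \emph{Rounding}~\cite{KP15}. Given a flow meeting integer demands, one can round each value up or down, preserving the demands and not raising the cost, in $O(m\log m)$ operations.
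\end{itemize}
We also use the following observation. Suppose that items sit at the vertices of a tree, and that we list them in depth-first order and cut the list into runs. The \emph{span} of a run is the least subtree containing it. Then every tree edge is in at most two spans, because the items below it are consecutive.

\subsection{Parameters and the Clock}

Let $g$ be a large constant, and let $k_0=\log^{O(1)}M$ be a large power of two. Choose powers of two $k_{j+1}\in[k_j^{1.01},k_j^{1.02}]$, stopping at the first $L$ with $k_L\ge M^2$. So $L=O(\log\log M)$. Set $z_j=k_j^g$, $\tau_0=1$, $\theta_0=z_0^{-2350}$, and
\[
S_j=z_j^{100},\quad \tau_{j+1}=\tau_j/S_j,\quad \theta_{j+1}=\theta_jz_j^{-47},\quad
\Theta_j=\theta_jz_j^{60},\quad W_j=z_j^{20},\quad \eta_j=\theta_j^2/\tau_j .
\]
The one exception is $S_L$, which is a larger constant power of $k_L$, fixed in Section~\ref{sec:circuit}. Since $\prod_{i<j}z_i\ge(z_j/z_0)^{50}$, we have
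\begin{equation}\label{eq:growth}
\theta_j\le z_j^{-2350},\qquad \eta_j\ge\eta_0(z_j/z_0)^{300},\qquad \eta_{j+1}=z_j^6\eta_j\ \ (j<L).
\end{equation}

The exponent in $c$ may depend on $g$ but not on $k_0$. As $\log k_j\ge1.01^j\log k_0$, we can choose $k_0$ so that every factor $c^{(j+1)^{O(1)}}$ that arises is at most $k_j$. We write $X\lesssim_jY$ for $X\le k_j^{O(1)}Y$, and drop $j$ when it is clear. \emph{The exponent in $k_j^{O(1)}$ never depends on $g$}, so such a factor is smaller than any fixed power of $z_j$ that we need. Note that $\prod_{i\le j}k_i\lesssim_j1$.

The algorithm simulates the time interval $[0,1]$, which is the \emph{block} of depth $0$. Let $J(d)=\min(\lfloor d/100g\rfloor,L)$. A block of depth $d$ is divided into $k_{J(d)}$ equal blocks of depth $d+1$, until the length $\tau_{L+1}$ is reached at a depth $H=O(gL)$. In particular, $2^H\le c$. A block of length $\tau_j$ is a \emph{$j$-window}, and a block of length $\tau_{j+1}$ is a \emph{$j$-step}.

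A point that separates two sub-blocks of a block of depth $d$ is an \emph{instant of depth $d$ and level $J(d)$}. Time $0$ has depth $0$. At an instant of level $J$, a $j$-step begins for each $j\ge J$, while the $j$-steps with $j<J$ are in progress.

\subsection{Reductions}\label{sec:reductions}

Replace each arc by a new vertex that supplies its capacity to the two ends of the arc, at the arc's cost to the head and for free to the tail. This gives an uncapacitated problem $\dv f=\chi$, $f\ge0$, in which all arcs go from a left side to a right side. We may assume that no vertex is isolated.

Add a hub, with an arc to each left vertex and an arc from each right vertex. Put $f=M^2$ on the old arcs. The demands then determine positive values of size $O(M^3)$ on the hub arcs. Let $\mu=2M^{12}$, and give the left side, the hub and the right side the potentials $2M^{10}$, $M^{10}$ and $0$. Give a hub arc $e$ the cost $M^{10}+\lceil\mu/f_e\rceil$. The slacks $s=\mathrm{cost}+\nabla x$ then satisfy $f_es_e=(1\pm1/M)\mu$. Hub arcs are so expensive that an optimal flow uses them only if the original problem is infeasible. From now on $m$ denotes the number of arcs of this graph, and we call them \emph{real edges}.

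We will decrease $\mu$ to $1/(10m)$, adding circulations to $f$ and gradients to $s$, and keeping $f,s>0$ and $\mu/4\le f_es_e\le3\mu$. Any such point satisfies $\ip{f-f^0}{s-s^0}=0$, where $(f^0,s^0)$ is the initial point. Hence $\ip{f}{s^0}+\ip{f^0}{s}\le M^{O(1)}$, and all entries of $f$ and $s$ lie between $M^{-O(1)}$ and $M^{O(1)}$.

\section{Matchings and Distances}

In this section graphs are unweighted and have $n\le M^{O(1)}$ vertices.

\begin{lemma}[Entropy]\label{lem:entropy}
There is a constant $C$ with the following property. Suppose that, starting from an empty graph, we insert matchings and delete $x$ edges in all. Suppose that each matching $N$, when inserted, crosses a cut that has at most $|N|/(C\log M)$ edges. Then $O((n+x)\log M)$ edges are inserted.
\end{lemma}
\begin{proof}
To an edge associate the matrix that averages the two corresponding coordinates. Let $P$ be the product of the matrices of the edges now present, latest on the left, and let $\Phi=-\sum_{u,v}P_{uv}\log_2P_{uv}$. As $P$ is doubly stochastic, $0\le\Phi\le n\log_2n$. Dropping or restoring one factor changes the entries of $P$ by at most $2$ in total, and so changes $\Phi$ by $O(\log M)$. To insert $N$, drop the edges of the cut, insert $N$, and restore them. Each edge of $N$ averages two rows with disjoint supports, which gains $2$. So $\Phi$ rises by at least $|N|$ if $C$ is large.
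\end{proof}

The next procedure certifies that most of a shrinking graph has small diameter. Its guarantee is stronger at instants of smaller depth.

\begin{lemma}[Monitor]\label{lem:monitor}
Let $X$ have degree at most $c$, and let $\epsilon\ge1/c$. A \emph{monitor of depth $d$} is started on $X$ in a block of depth $d$, and edges of $X$ are deleted at later instants in the block. The monitor permanently \emph{flags} at most $n/10$ vertices. It may \emph{quit}, returning a cut with at most $\epsilon n$ edges and at least $n/10$ vertices on each side. Until then, after every instant of depth $d'$, any two unflagged vertices are within distance $c^{d'+1}$. It takes time $c\,k_{J(d)}n$, plus $k_J^{O(1)}$ for each deletion at an instant of level $J$.
\end{lemma}
\begin{proof}
To \emph{carve} a ball is to grow it, in the part of the graph not yet carved, until the number of edges leaving it is at most $\epsilon/10$ times its size. Choose $\varrho=c$ so that this happens within radius $\varrho$ and $|X|/\varrho\le\epsilon n/20$. Let $\Delta=O(\log M)$ and $R=c\,k_{J(d+1)}$ be large enough. The monitor will itself delete at most $3\epsilon n/10$ edges from its copy of $X$.

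The monitor keeps a \emph{core} of more than $n/2$ vertices, and an Even--Shiloach forest from the core. It flags the vertices farther than $\varrho$ from the core. The ball of radius $\varrho$ about a flagged vertex has fewer than $n/2$ vertices ever after. If more than $n/10$ vertices would be flagged, it carves balls about them until at least $n/10$ vertices are covered, and quits with their union.

A \emph{reset} carves all of $X$. If no ball has $0.9n$ vertices, then some union of balls has between $0.1n$ and $0.9n$, and the monitor quits. Otherwise let $B$ be the large ball. If $n<100R$ or $d=H-1$, the core is $B$, and we reset after each deletion.

In the remaining case, cut the depth-first order of a breadth-first tree of $B$ into $n'\ge0.89n/R$ runs of exactly $R$ vertices, ignoring the remainder. Let $X'$ be an empty graph on the runs. Start a monitor of depth $d+1$ on $X'$, with parameter $1/(20C\log M)$. The core is the union of the runs that are unflagged and have intact spans. Each edge of $X'$ will stand for a path in $X$, and is deleted when this path or the span at either end loses an edge.

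When the inner monitor quits, greedily match intact runs across its cut by paths of length at most $\varrho$, edge-disjoint from all paths chosen since the reset. One Even--Shiloach forest finds these paths. If there are at least $n'/20$, add them to $X'$ and restart the inner monitor and the core's forest. If not, two subsets of $B$ with $0.035n$ vertices each are more than $\varrho$ apart once the chosen paths are removed. They are then separated by at most $|X|/\varrho+\Delta n'\varrho\le\epsilon n/10$ edges. Delete these edges and reset. After three such failures no component has $0.9n$ vertices, and the monitor quits.

We also reset at the start, at every instant of depth $d$, and whenever $n'/(30\Delta)$ deletions have accumulated. Deletions that cause a reset are not passed on. A deletion destroys at most $3\Delta$ edges of $X'$, so by Lemma~\ref{lem:entropy} fewer than $\Delta$ matchings are added between resets. At least $0.8n'$ runs are in the core, so it is large enough.

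Just after a reset, unflagged vertices are within $4\varrho$ of each other. At other instants, the bound of the inner monitor is multiplied by $O(\varrho)$. This gives $c^{d'+1}$. By the choice of $R$, each start of the inner monitor costs at most $n$, apart from deletions. So a reset and its matchings cost $cn$. Each deletion pays $cR$ towards resets and causes at most $3\Delta$ inner deletions, and at an instant of depth $d'$ this stops by depth $d'$.
\end{proof}

\section{The Preconditioner}\label{sec:precond}

The preconditioner is a chain of graphs with lengths, $G_0,G_1,\dots$, called \emph{layers}. Let $D=110g$. \emph{Level} $j$ consists of the layers $jD,\dots,jD+D-1$, and $G_{jD}$ is its \emph{head}. Every real edge lies in exactly one head. At the start of each $j$-step, level $j$ is built from its head. We let $U_t$ be the union of the layers from $t$ on.

In each layer some vertices are \emph{hidden}, and all the others \emph{pass}. A vertex hidden in a layer meets no edge of a later layer. It has weights $\lambda_C(v)\ge0$ that sum to $1$, passing vertices $a_C$ called its \emph{roots}, and a flow $R_v$ in the layer that sends $\lambda_C(v)$ units from $v$ to each $a_C$. Potentials will move so that
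\begin{equation}\label{eq:interp}
\dot x_v=\sum_C\lambda_C(v)\,\dot x_{a_C}+\ip{\hat b}{R_v}\qquad\text{for hidden }v,
\end{equation}
where the \emph{offsets} $\hat b_e$ are supplied in Section~\ref{sec:phase}.

A layer \emph{makes} virtual edges, each standing for a walk in the layer between passing vertices. These are of two kinds. \emph{Links} go into the next layer. \emph{Carriers} go into the head of a later level. At an instant of level $J$, the user may \emph{discard} virtual edges of $G_{JD}$. The chain responds with \emph{repairs}, which may push real edges out of their heads.

\begin{theorem}\label{thm:precond}
The chain can be maintained deterministically so that the following hold.
\begin{itemize}
\item[(a)] If later levels hold $x$ real edges and carriers, then building level $j$ takes time $\lesssim|G_{jD}|+x$ and sends at most $z_j^{-109}|G_{jD}|+k_jx$ links to the next head. A virtual edge $a$ that level $j$ sends to a later head expands to a walk in $G_{jD}$ of length $\lesssim W_j\ell_a$. The walks made in one step use each edge $\lesssim1$ times.
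\item[(b)] If $n_i$ edges are discarded at level $i$ in all, then the number of repairs at instants of level $J$ is at most $\sum_{i\ge J}k_i^{O(1)}n_i$. Apart from the time in (a), the total time is $\sum_ik_i^{O(1)}n_i$. Each discard pushes out at most one real edge.
\item[(c)] Take a function that is constant on each component of $U_{t+1}$, and replace its value at each vertex hidden in layer $t$ by the $\lambda$-average over the roots. The result is constant on each component of $U_t$.
\item[(d)] Let $j<L$. Suppose that \eqref{eq:interp} holds, with $|\hat b_e|\le3\theta_i\ell_e/\tau_i$ in each level $i$. Suppose that for $i>j$, the potential difference across each virtual edge $a$ of $G_{iD}$ changes by at most $10\theta_i\ell_a$ over any part of its life. Then the potential difference across an edge $e$ of $G_{jD}$ changes by $\lesssim\theta_{j+1}\ell_e/W_j$ over any part of a $j$-step in which $e$ is present.
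\end{itemize}
\end{theorem}

We describe the chain in the next three subsections, and prove the theorem in Section~\ref{sec:analysis}.

\subsection{Building a Layer}

Let $G$ be a layer of level $j$, and let $k=k_j$. Vertices isolated in $G$ pass, and we ignore them. Let $N(v)$ be the $k$ vertices nearest to $v$, or its whole component if that is smaller. The \emph{terminals} are: the ends of edges in later levels; the vertices of degree more than $k$; the vertices in more than $k^2$ sets $N(v)$; a greedy hitting set for the sets $N(v)$ of size $k$; and one vertex of each component that still has no terminal. All other vertices are initially hidden.

Let $\rho(v)$ be the distance from $v$ to the terminals, and let $B(v)$ be the open ball of this radius about $v$. Then $B(v)\subseteq N(v)$, and each vertex lies in at most $k^2$ such balls.

Compute a cover at every \emph{scale} $r$, that is, every power of two between $\ell_{\min}/(80c_0)$ and $32k\ell_{\max}$. Number the terminals of each cluster $0,1,2,\dots$ in depth-first order of its tree. Whenever $q2^i$ and $(q+1)2^i$ both occur, join these terminals by a link that stands for the tree path. Its length is $c_0r$, divided by $W_j$ if $G$ is the last layer of its level. Each edge is on at most $c$ links, and two terminals within distance $r$ are joined by $O(\log M)$ links of scale $r$. If $x$ edges lie in later levels, the number of links is at most $c(|G|/k+x)$, and it is also at most $c|G|$. Lengths change by a factor $k^{O(g)}$ per level, so all lengths lie between $M^{-O(1)}$ and $M^{O(1)}$.

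Let $\zeta$ be the piecewise linear function that is $1$ on $[1,2]$ and $0$ outside $[1/2,4]$. For a hidden vertex $v$ and a cluster $C$ of scale $r$, let $\lambda_C(v)$ be proportional to
\begin{equation}\label{eq:weights}
\zeta\Big(\frac{\rho(v)}{20c_0r}\Big)\cdot\min\Big\{1,\ \max\Big\{0,\ \frac{2\dist(v,V\setminus C)}{r}-1\Big\}\Big\}.
\end{equation}
These numbers have sum at least $1$, and at most $4c_0$ of them are nonzero. If $\lambda_C(v)>0$, then $10c_0r\le\rho(v)\le80c_0r$, so $C\subseteq B(v)$. Fix a vertex $o_C\in C$ and let $a_C$ be a nearest terminal to it. The \emph{root walk} of $(v,C)$ follows a minimum spanning tree of $G[C]$ from $v$ to $o_C$, and then a shortest path to $a_C$. Its length is at most $2k\rho(v)$, and $\dist(v,a_C)\le2\rho(v)$. We let $R_v$ be the $\lambda$-average of the root walks of $v$. A terminal is its own only root, and has $R_v=0$.

The \emph{scale} $r(e)$ of an edge $e=uv$ is $4(\rho(u)+\rho(v)+\ell_e)$, rounded up to a power of two. The edge is \emph{short} if $\ell_e\le\min(\rho(u),\rho(v))/k^2$. The components of the short edges divide the hidden vertices into \emph{groups}.

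\begin{lemma}\label{lem:layer}
A layer is built in time $\lesssim|G|+x$. Each edge is on $\lesssim1$ root walks. A group has at most $k$ vertices and at most $c$ roots. For each edge $e=uv$,
\[
\textstyle\sum_C|\lambda_C(u)-\lambda_C(v)|\le c\,\ell_e/r(e)\qquad\text{and}\qquad\norm{R_u-R_v}\lesssim\ell_e .
\]
\end{lemma}
\begin{proof}
Only truncated searches, covers and spanning trees are computed. An edge on the root walk of $(v,C)$ has an end in $B(v)$ or in $B(o_C)$, and $|C|\le k$. This bounds the number of walks through it.

A path of at most $k$ short edges from $v$ has length at most $2\rho(v)/k$, and so stays in $B(v)$. Hence the group of $v$ has at most $k$ vertices, all this close to $v$. If $\lambda_C(v)>0$, then $\dist(v,V\setminus C)>r/2>2\rho(v)/k$. So $C$ contains the group, and there are at most $c$ such clusters.

If $\ell_e\ge\min(\rho(u),\rho(v))$, the two inequalities are immediate. Otherwise $r(e)=O(\rho(v))$, and the first holds because \eqref{eq:weights} is $(3/r)$-Lipschitz. The second follows from the first and the fact that the root walks of $(u,C)$ and $(v,C)$ differ by a path in the minimum spanning tree. That path has at most $k$ edges, each of length at most $\ell_e$.
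\end{proof}

\subsection{Removing Edges}

For each edge $e=uv$, we create a \emph{pair} of scale $r(e)$ for every two distinct vertices among the roots of $u$ and $v$. The ends of a pair are within distance $r(e)$. Its \emph{walk} is made of two root walks and possibly $e$. A layer has at most $c|G|$ pairs. To \emph{buy} a pair is to make a carrier for its walk.

A carrier made in level $j$ has length $1/(k_j^4W_j)$ times the length of its walk. If it is made at an instant of level $J>j$, it goes into $G_{JD}$. If it is made while level $j$ is being built, it goes into the next head. A virtual edge of $G_{iD}$ expires at the end of the $i$-window. If a carrier expires at an instant of level $J$, and its maker's step is still in progress, it is \emph{renewed} by a new copy in $G_{JD}$. This happens at most $L$ times.

To \emph{expose} a group is to let its vertices pass, and to make a carrier for each of its intact root walks and short edges. The user may expose groups while their layer is being built. At an instant of level $J$, we remove the discarded edges and apply the following rules in the layers before $JD$.
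\begin{enumerate}
\item If a carrier is removed while its walk is intact, remove the first edge of the walk. If an edge is removed, remove every virtual edge whose walk contains it. Repeat until neither rule applies.
\item \emph{Open} each edge $e$ that was removed, or that has an end with a broken root walk. This withdraws the pairs of $e$ and, if $e$ is still present, makes a carrier for $e$ alone.
\item Buy the pairs requested in Section~\ref{sec:guard}.
\item Whenever an edge of layer $t$ is opened, or layer $t$ makes or loses a carrier, \emph{touch} the two ends of that edge or carrier in each of the layers $t,\dots,JD-1$. When a hidden vertex is touched, expose its group. A vertex is touched at most once per layer at each instant.
\end{enumerate}
The \emph{repairs} are the removals, openings, touches, new carriers and renewals. When a carrier is removed, its walk is broken, so every edge that relied on it is opened. The carriers of one step use each edge $\lesssim1$ times, since hidden vertices have degree at most $k$.

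In the next lemma, the \emph{change} of an edge or a pair is the absolute change in the potential difference between its ends.

\begin{lemma}[Interpolation]\label{lem:interp}
Let $e$ be in layer $t$ throughout an interval $I$ in which \eqref{eq:interp} holds. Suppose that, over every subinterval, each pair of scale $r$ in this layer changes by at most $\gamma r$ until it is withdrawn. Suppose also that each carrier of the layer changes by at most $\gamma/k^4$ times the length of its walk. Then $e$ changes by at most
\[
\big(c_1\gamma+k^{O(1)}|I|\max\nolimits_{e'}|\hat b_{e'}|/\ell_{e'}\big)\,\ell_e,\qquad\text{where }c_1\le c.
\]
The same holds at a fixed time, without the second term, for the differences of a function that is the $\lambda$-average of its roots at each hidden vertex.
\end{lemma}
\begin{proof}
Cut $I$ where $e$ is opened and where its ends are exposed. If $e$ is open, or is short and exposed, it has its own carrier. Otherwise, first suppose that no end has been exposed. Then
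\[
\nabla\dot x(e)=\sum_C(\lambda_C(u)-\lambda_C(v))\,\dot x_{a_C}+\ip{\hat b}{R_u-R_v}.
\]
The coefficients sum to zero and any two roots form a pair, so Lemma~\ref{lem:layer} gives the bound. If an end $v$ has been exposed and $e$ is not short, then $\rho(v)\le2k^2\ell_e$. The carriers of its root walks keep the change of $x_v$ within $2k\rho(v)\gamma/k^4\le\gamma\ell_e$ of that of the average of its roots. The missing term $\ip{\hat b}{R_v}$ is covered because $\norm{R_v}\lesssim\ell_e$.
\end{proof}

\subsection{Guarding the Pairs}\label{sec:guard}

We must keep the ends of each pair close in the later layers, while buying few pairs. Each layer and scale is treated separately.

\paragraph{Paths.}
Let $\Gamma_d=c_2^{(d+1)^3}$ for a large $c_2\le c$. Consider the start of a block of depth $d$, and let $J=J(d)$. Give the edges of a layer $t<JD$ of level $j$ the weight $\omega_t(d)\ell_e$, where
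\[
\omega_t(d)=\Gamma_d^{\,JD-t}/W_j .
\]
Give the virtual edges of $G_{JD}$ the weight $\ell_e$, so that $\omega_{JD}(d)=1$. Let $U_t^d$ consist of these weighted edges in the layers $t,\dots,JD$.

We single out some paths of this snapshot as \emph{segments}. In a layer before $JD$, they are the shortest paths from a hidden vertex $v$ to its nearest passing vertex $p(v)$, and to each vertex nearer than $p(v)$. We put $p(v)=v$ if $v$ passes. In $G_{JD}$, they are the paths of the links that our construction would make from the virtual edges if every vertex were a terminal. The ends of removed edges pass, so $\dist(v,p(v))\le\rho(v)$. Thus each edge is on $\lesssim1$ segments. A segment is \emph{cut} when one of its edges is removed.

The \emph{$d$-path} of a pair $\{u,v\}$ of layer $t$ is found as follows. In each layer $t+1,\dots,JD-1$ in turn, note the segment from $u$ to $v$ if there is one, and then replace $u,v$ by $p(u),p(v)$. In $G_{JD}$, note the path through a common cluster of least scale. Each note gives a path between the original ends, and we take the lightest. It has at most $c$ segments, and it is the same whenever in the block we ask for it.

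\paragraph{Placing the pairs.}
When its layer is built, a pair \emph{rests} on a path of $O(\log M)$ links, and has \emph{generation} $0$. Later it may rest on a $d$-path or belong to a \emph{pool of depth $d$}. In either case we say that it is \emph{placed at depth $d$}, and the placement ends with the current block of depth $d$. A pair becomes \emph{loose} when its placement ends or its resting path loses an edge.

A pool may also \emph{evict} a pair, which becomes loose and gains one generation. Finally, a pool of depth $d$ may \emph{select} a pair. The pair leaves the pool, and is bought at the first instant, from the present one on, of depth at most $d$. If that instant is in the future, the pair becomes loose. So, until it is bought, a selected pair is placed only at depths greater than $d$.

At an instant of depth $d$, we first let the surviving pools react. We then take the loose pairs in order of generation. A pair whose $d$-path is uncut rests on it. The other loose pairs of one generation form a new pool of depth $d$.

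\paragraph{Pools.}
A \emph{hit} to a pool is a cut segment on the $d$-path of one of its original pairs, or the withdrawal of one of them. Let $h$ be the number of hits so far, rounded up to a power of two. The pool starts afresh on its remaining set $A$ of pairs whenever $h$ changes. It uses parameters $\kappa=1/c$ and $\Lambda=c$, and sets $n_0=30\Lambda h/\kappa$. If $|A|\le n_0$, it selects all of $A$.

Otherwise, regard the uncut segments on the paths as edges, and grow a breadth-first forest from the ends of the cut ones. It has at most $2h$ trees, has depth at most $c$, and reaches both ends of every pair. In each tree, cut the depth-first list of pair ends into runs of $\lceil2|A|/n_0\rceil$, the last possibly shorter. We call these runs \emph{cells}. There are at most $2n_0$ cells, and the pairs form a graph on them. A selected pair is \emph{destroyed} if it is withdrawn or the span of one of its cells is cut.

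To \emph{retire} a cell is to evict the pairs at it. A cell is retired when its span is cut or $\Lambda$ selected pairs meet it. The pool runs the following procedure on the set of all cells.

\medskip\noindent\textbf{Algorithm:} \texttt{hold}$(Y)$, where $Y$ is a set of $n$ cells with the pairs among them.
\begin{enumerate}
\item Let $X$ be the empty graph on $Y$. Its edges will be selected pairs, and are deleted when destroyed. If $n/10$ of the pairs selected by this call are ever destroyed, retire the cells still in its care and stop.
\item Begin a \emph{round}: start a monitor of depth $d$ on $X$, with $\epsilon=\kappa/(C\log M)$. A \emph{source} is an unflagged cell that has not yet been an anchor in this round.
\item Each flagged cell $y$ that has pairs needs an \emph{attachment}. This is a path of undestroyed selected pairs from $y$ to an unflagged cell, its \emph{anchor}. When it has none, look for a path of at most $O(\log M/\kappa)$ remaining pairs from $y$ to a source.
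\begin{enumerate}
\item If there is one, select its pairs and use it as the attachment.
\item If not, grow a ball $Y'$ about $y$ until the pairs leaving it are at most a $\kappa$ fraction of the pairs meeting it. Evict those leaving it, and hand the others to \texttt{hold}$(Y')$. The cells of $Y'$ remain vertices of $X$.
\end{enumerate}
\item When the monitor quits, take a maximal matching of pairs across its cut. If it has at least $\kappa n$ pairs, select them, add them to $X$, and go to 2. Otherwise retire the matched cells, call \texttt{hold} on each side, and stop.
\end{enumerate}

A \emph{spell} of a pair is an interval in which it rests on one path, or stays in one round of one call with the attachments of its two cells unchanged. During a spell in a pool, its ends are joined by a walk made of spans, the attachments, and a path of $X$ between unflagged cells.

\begin{lemma}\label{lem:pool}
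For suitable $\kappa$ and $\Lambda$, each pair has at most $c$ spells. A pool selects at most $c$ pairs per hit. It takes time $c$ per pair, plus $k_J^{O(1)}$ for each hit at an instant of level $J$.
\end{lemma}
\begin{proof}
Consider one value of $h$. By Lemma~\ref{lem:entropy}, a call has $O(\log M/\kappa)$ rounds, which also bounds the degree of $X$. In a round, a new attachment is caused by a flagged cell, a flagged anchor or a destroyed pair. So there are at most $3n/10$ attachments, and at least $0.6n$ sources remain. The ball in step 3(b) has radius $O(\log M/\kappa)$ and so contains no source. Thus a subcall has at most $0.9n$ cells, and each cell is in $O(\log M)$ calls.

It follows that at most $c_3n_0$ pairs are selected, where $c_3$ depends on $\kappa$ but not on $\Lambda$. Take $\Lambda=2c_3/\kappa$, so that at most $\kappa n_0$ cells are retired for meeting too many. A hit cuts at most two spans and destroys at most $3\Lambda$ pairs. So step 1 retires at most $30\Lambda h=\kappa n_0$ cells. Step 4 retires $O(\kappa n_0\log M)$ cells, and step 3(b) evicts $O(\kappa|A|\log M)$ pairs. A cell holds at most $3|A|/n_0$ ends. Over all values of $h$, the pool therefore evicts an $O(\kappa\log^2M)$ fraction of its pairs.

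Now follow a pair through a period with no eviction or selection. In a block of depth $d$, it rests at most once on its $d$-path, and if it joins a pool of depth $d$ it stays to the end of the block. So it is placed at most twice at depth $d$, and at greater depths in at most two sub-blocks. This gives $O(2^H)$ placements. Successive selections are by pools of increasing depth. Hence a pair is placed $O(H2^H)\le c$ times in one generation. Choose $\kappa$ so small that at most half of each generation is ever evicted. Then there are $O(\log M)$ generations. A cell gets at most $\Lambda$ attachments, so the bound on spells follows.

Step 3 uses one Even--Shiloach forest per round. The monitors have at most $ch$ vertices and $ch$ deletions in all, so Lemma~\ref{lem:monitor} bounds their time.
\end{proof}

\subsection{Analyzing the Preconditioner}\label{sec:analysis}

\begin{lemma}[Distances]\label{lem:dist}
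Consider the start of a block of depth $d$, and a layer $t<J(d)D$. The ends of each pair of scale $r$ in this layer, if it has not been withdrawn, are within distance $\omega_t(d)r/c_1$ in $U^d_{t+1}$. Its $d$-path has weight at most $c^{d+1}\omega_t(d)r$.
\end{lemma}
\begin{proof}
We first show that the first claim, for all layers, gives the second. Take a function that is $1$-Lipschitz on $U^d_{t+1}$. By Lemma~\ref{lem:interp} with $\gamma=\omega_t(d)/c_1$, its interpolation is $1$-Lipschitz on $U^d_t$. So passing vertices have the same distances in these two graphs.

Let $u,v$ be at distance $\delta$ in $U^d_t$. If $\delta<\dist(u,p(u))$, a segment joins them with weight $\delta$. Otherwise $\dist(u,p(u))\le\delta$ and $\dist(v,p(v))\le2\delta$, so $p(u)$ and $p(v)$ are within $4\delta$ in $U^d_{t+1}$. The $d$-path is therefore within a factor $c\,4^{J(d)D}\le c^{d+1}$ of shortest.

We prove the first claim by induction on $d$. Every current placement has some depth $d_1<d$. For $t<t'\le J(d_1)D$, the definition of the weights gives
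\[
\frac{\omega_{t'}(d)}{\omega_{t'}(d_1)}\le\frac{\Gamma_{d-1}}{\Gamma_d}\cdot\frac{\omega_t(d)}{\omega_t(d_1)} .
\]
So an uncut $d_1$-path, or a path in an uncut span, now has weight at most $c^{d+1}(\Gamma_{d-1}/\Gamma_d)\omega_t(d)r$. The same bound holds for an initial path of links and for the carrier of a bought pair.

By Lemma~\ref{lem:monitor}, the ends of a pair in a pool are joined by at most $c^{d+1}$ span paths and selected pairs. Each of these selected pairs is bought or is placed at a greater depth. Expanding at most $d$ times gives a walk of weight $c^{O(d^2)}(\Gamma_{d-1}/\Gamma_d)\omega_t(d)r$. This is small enough if $c_2$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:precond}]
(a) Apply the bound on the number of links $D$ times, using $c^D\le k_j$. Inside a level a link is at least as long as its walk, which gives the bound on expanded walks. The work of $c$ per pair in Lemma~\ref{lem:pool} is charged to the building of the layer.

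(b) The first rule in step 1 removes one chain of edges, in decreasing levels, and only its last edge can be real. Removals then multiply by $c$ per layer through links, and by $k_i^{O(1)}$ per level through carriers. Exposures multiply by $c$ per layer, as a group has at most $c$ roots. So a discard or a purchase at level $J$ causes $\lesssim_J1$ repairs, not counting further purchases.

Hits come only from removals and openings in the pool's block, and a block of depth $d$ has at most $c\,k_{J(d)}$ pools of depth $d$. So a discard at level $i$ causes $\lesssim_i1$ hits and selections in all. The resulting purchases and renewals occur at instants of level at most $i$.

The segments in a layer before $JD$ are kept in a table. A repair changes $\lesssim1$ entries, and we keep old entries with their times. The covers of $G_{JD}$ are computed at most once for each block, and charged to the build of level $J$ at the start of that block. A $d$-path is then found in time $c$.

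(c) The ends of each pair that is not withdrawn are connected in $U_{t+1}$. For $t<LD$ this is Lemma~\ref{lem:dist} with $d=H$, and in level $L$ the pairs never leave their links. Apply Lemma~\ref{lem:interp} with $\gamma=0$.

(d) Let $K_J=c_4^{(J+1)^5}$ for a large $c_4\le c$. We prove the following by downward induction on $t\ge jD$. \emph{If layer $t$ has level $i$ and $i<J\le L$, then within a $J$-window each edge $e$ of $G_t$ changes by at most $K_J^{JD-t}\theta_J\ell_e/W_i$.} Part (d) is the case $t=jD$, $J=j+1$, because $K_J^{JD}\le k_J$.

Put $\gamma_J=K_J^{JD-t-1}\theta_J/W_i$. Within a $J$-window, an edge of a later layer before $JD$ is covered by the induction, and a virtual edge in the head of a level $J$ or later changes by at most $10\theta_J$ times its length. So a link of layer $t$ and scale $r$ changes by at most $c\gamma_Jr$. A carrier of layer $t$, with all its renewals, changes by at most $c\gamma_J/k_i^4$ times the length of its walk.

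A $d_1$-path is used only inside a $J(d_1)$-window, so for such a path we may take $J\ge J(d_1)$. Each of its edges then changes by at most $10W_i\gamma_J$ times its weight at depth $d_1$. By Lemma~\ref{lem:dist}, we conclude that within a block of depth $d$, every resting path, span path and bought pair of scale $r$ changes by at most $\beta_dr$, where
\[
\beta_d=c^{O((J(d)+1)^4)}\,\gamma_{J(d)} .
\]

For $d\ge q$, let $V(q,d)\,r$ be the largest change of a pair over an interval that lies in a block of depth $d$, and in which the pair is bought, on its initial links, or placed at depths at least $q$. Split such an interval into spells. Cut a spell in a pool at its last interior instant of depth at most $d'$, for each $d'\ge d$. Each piece then lies in a block of some depth $d'\ge d$, and either ends at an instant of depth $d'$ or has $d'=H$.

At the end of the piece (just before the end, if $d'=H$), the monitor provides a path of at most $c^{d'+1}$ edges of $X$. Since $X$ only loses edges during a round, this path was present throughout the piece. Its selected pairs are bought or placed at depths greater than $q$, and in the latter case lie in one block of depth $q+1$. Therefore
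\[
V(q,d)\le\sum_{d'\ge d}c^{d'+2}\Big(\beta_{d'}+V\big(q+1,\max(d',q+1)\big)\Big),\qquad V(H,H)\le c\,\beta_H .
\]
When we unroll this, a term that ends with $\beta_{d'}$ has passed through at most $d'+1$ sums, all at depths at most $d'$. So within a $J$-window a pair changes by at most
\[
\max_{J'\ge J}\ c^{O((J'+1)^4)}\gamma_{J'}\,r\ \le\ K_J\gamma_Jr/(2c_1).
\]
Here we used that $K_J\gamma_J$ decreases with $J$, as $K_J^{JD}\le k_J$ and $\theta_{J+1}=\theta_Jz_J^{-47}$.

Now apply Lemma~\ref{lem:interp}. Its second term is $\lesssim_i\theta_i\tau_J/\tau_i\le z_i^{-53}\theta_J$, which is less than $\theta_J/(2W_i)$. This completes the induction.
\end{proof}

\section{One Phase}\label{sec:phase}

Divide $s$ by $\mu$, and let $\varphi_e=2\sqrt{f_es_e}-2$.

\begin{theorem}[One Phase]\label{thm:phase}
Suppose that $|\varphi_e|\le20\Theta_0$ for all $e$. In deterministic time $m\,z_0^{O(1)}$, we can add a circulation to $f$ and a gradient to $s$ so that both remain positive and $|\varphi_e|\le5\Theta_0$ for all $e$.
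\end{theorem}

We chose $\varphi$ for the following property. Let $w_e=\sqrt{s_e/f_e}$, and suppose that $f_es_e$ is near $1$. If $f_e$ increases by $u/w_e$ and $s_e$ by $w_ep$, with $u$ and $p$ small, then $\varphi_e$ increases by
\begin{equation}\label{eq:linear}
u+p+O(u^2+p^2).
\end{equation}

\subsection{The Circuit}\label{sec:circuit}

An edge $e$ in the head of level $j$ has two \emph{states} $\alpha_e$ and $\sigma_e$, initially zero. A real edge has two states for every level, and those of the levels where it is absent do not move.

At the start of a $j$-step we fix $w_e$. For a real edge it is $\sqrt{s_e/f_e}$, and for a virtual edge it is $\ell_e$. We also fix $\bar\alpha_e=\alpha_e$ and $\hat\theta_e=\max(\theta_j,|\alpha_e|,|\sigma_e|)$. A real edge gets the length $\ell_e=w_e\hat\theta_e/\theta_j$. Virtual edges will always have $\hat\theta_e=\theta_j$, so this formula holds for them too.

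\paragraph{Currents.}
Each layer receives a vector of demands, and layer $0$ receives zero. A head subtracts from it the divergence of the currents $-\bar\alpha_e/(\tau_jw_e)$ on its edges. Call the resulting vector $d^t$. The layer moves the demand of each hidden vertex to its roots, in the proportions $\lambda$, and hands the result to the next layer. Working backwards through the layers, we define
\[
y^t=\sum_{v\text{ hidden}}d^t_vR_v+\sum_{a\text{ made by layer }t}i_a\cdot\mathrm{walk}(a).
\]
The \emph{current} on an edge $e$ of $G_t$ is $i_e=y^t_e-\bar\alpha_e/(\tau_jw_e)$ in a head, and $i_e=y^t_e$ otherwise.

The demands received by layer $t$ sum to zero on each component of $U_t$. This follows by induction from Theorem~\ref{thm:precond}(c). Level $L$ has $\lesssim_Lm$ edges in its head, so by part (a) its last layer makes no links and hands on no demand. A backward induction now shows that the edges of $U_t$ that are real, or were made before layer $t$, carry currents that meet the demands received by layer $t$. For $t=0$, this says that the currents on the real edges form a circulation. We set $\dot f_e=i_e$.

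While building a layer of level $j<L$, we call a group $Z$ \emph{overloaded} if
\begin{equation}\label{eq:overload}
\tau_{j+1}\max_e\ \ell_e\Big|\sum_{v\in Z}d^t_vR_v(e)\Big|>k_j^{C_1}W_j\theta_{j+1},
\end{equation}
where $C_1$ is a large constant independent of $g$. We expose the overloaded groups at once.

Let $\xi$ be the flow in $G_{jD}$ obtained by adding $d^t_vR_v$ over the hidden vertices of all layers of level $j$, and expanding links into walks. During the step, the demand at a vertex of a layer changes only if the vertex is touched. So $\xi$ changes only by losing the terms of groups that are exposed, and at all times
\begin{equation}\label{eq:static}
\tau_{j+1}\ell_e|\xi_e|\lesssim W_j\theta_{j+1}=z_j^{-27}\theta_j\qquad(j<L).
\end{equation}
In level $L$ we have $\ell_e|\xi_e|\le M^{O(1)}$, independently of $S_L$. We choose $S_L$ so large that $\tau_{L+1}\ell_e|\xi_e|\le\theta_L/4$.

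\paragraph{Potentials and states.}
Let $\xi^0$ be the value of $\xi$ at the start of the step, and fix $\bar\sigma_e=\sigma_e+\tau_{j+1}w_e\xi^0_e$. A real edge has $b_e=0$, and a virtual edge has $b_a=\ip{\hat b}{\mathrm{walk}(a)}$. The offset is $\hat b_e=b_e-w_e\bar\sigma_e/\tau_j$ in a head, and $\hat b_e=b_e$ otherwise.

Hidden vertices move by \eqref{eq:interp}, and vertices that pass every layer do not move. We set $\dot s=\nabla\dot x$. For an edge in a head, let $u_e=w_ei_e$ and $p_e=(\nabla\dot x(e)-b_e)/w_e$. Its states obey
\begin{equation}\label{eq:states}
\dot\alpha_e=p_e+(\bar\sigma_e-\bar\alpha_e)/\tau_j+q_e,\qquad
\dot\sigma_e=w_ey_e-\bar\sigma_e/\tau_j ,
\end{equation}
so that $\dot\alpha_e+\dot\sigma_e=u_e+p_e+q_e$. The \emph{drive} $q_e$ is zero on virtual edges. On a real edge it is the initial value of $\varphi_e$, plus the debt payments defined below.

When a real edge finishes a step or is pushed out, we add to $\alpha_e$ a \emph{correction}, namely the error term in \eqref{eq:linear}.

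\medskip\noindent\textbf{Algorithm:} \texttt{instant}$(J)$, run at each instant of level $J$. All real edges start at level $0$.
\begin{enumerate}
\item End the steps of the levels $j\ge J$, and bring their states up to date.
\item Each virtual edge of $G_{JD}$ with a state larger than $\theta_J$ in absolute value \emph{trips}. Discard these edges and repair the chain.
\item Take each real edge that was pushed out or is in a level $J$ or later. Put it in the first level $j\ge J$ that is later than the levels of all its unpaid debts. If one of its level-$j$ states exceeds $\Theta_j$ in absolute value, it \emph{trips}: both states are set to zero, their sum becomes a \emph{debt of level $j$}, and the edge tries level $j+1$.
\item Build the levels $J,\dots,L$ in order.
\end{enumerate}
A debt of level $j$ is paid into the drive at a constant rate, ending at the first multiple of $\tau_j$ that is at least $k_j\tau_j$ later.

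We will prove that level $L$ never receives an edge. Until then, three conventions keep the process well defined. A real edge that trips at level $L$ stays there and incurs no debt. The numbers $w_e$ are clipped to the polynomial range implied by Section~\ref{sec:reductions}. Corrections are clipped to size $\theta_j/S_j^2$.

\subsection{Analyzing the Circuit}

\begin{lemma}\label{lem:step}
In level $j$ we have $|\hat b_e|\le3\theta_j\ell_e/\tau_j$. For an edge in the head, over any part of a step,
\[
\Big|\int p_e\Big|\lesssim S_j^{-0.67}\hat\theta_e,\qquad \Big|\int p_e\Big|\le\theta_j,\qquad\Big|\int u_e\Big|\le\theta_j,
\]
and each state moves by at most $\theta_j$. For a virtual edge in the head, $|\int u_e|$ and $|\int\nabla\dot x(e)|/\ell_e$ are at most $10\theta_j$ over any part of its life.
\end{lemma}
\begin{proof}
By \eqref{eq:static} and the choice of $S_L$, we have $|\bar\sigma_e-\sigma_e|\le\theta_j/4$. So $w_e|\bar\sigma_e|\le2\theta_j\ell_e$. By induction on the level and Theorem~\ref{thm:precond}(a), a virtual edge sent from level $i<j$ has $|b_a|/\ell_a\lesssim_iW_i\theta_i/\tau_i\le z_i^{-33}\theta_j/\tau_j$. This proves the first claim.

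We prove the rest by downward induction on $j$. For $j<L$, Theorem~\ref{thm:precond}(d) and the bound on $b_e$ give
\[
\Big|\int p_e\Big|\lesssim\frac{\ell_e}{w_e}\Big(\frac{\theta_{j+1}}{W_j}+\frac{\theta_j}{S_j}\Big)\le2z_j^{-67}\hat\theta_e .
\]
Theorem~\ref{thm:precond}(a), the bound on $\int u$ in later heads, and \eqref{eq:static} give $|\int w_ey_e|\lesssim W_j\theta_{j+1}$. In level $L$ nothing lies later, so $y=\xi$, and Lemma~\ref{lem:interp} applied $D$ times gives $|\int p_e|\lesssim\hat\theta_e/S_L$. We have $\hat\theta_e\le\Theta_j=z_j^{60}\theta_j$, and the drive contributes at most $z_j^{-39}\theta_j$ in a step. The bounds by $\theta_j$ now follow from \eqref{eq:states}.

A virtual edge lives for at most $\tau_j$. Its states never exceed $2\theta_j$, and $|\bar\sigma_e-\bar\alpha_e|\le3\theta_j$. The last claim follows by integrating
\[
u_e=\dot\sigma_e+(\bar\sigma_e-\bar\alpha_e)/\tau_j,\qquad p_e=\dot\alpha_e-(\bar\sigma_e-\bar\alpha_e)/\tau_j.\qedhere
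\]
\end{proof}

The \emph{energy} of two states of level $j$ is $(\alpha^2+\sigma^2)/(2\tau_j)$. Let $E_j\eta_j$ be the total energy of the states that trip at level $j$, and let $Q=\sum_jE_j\eta_j$. At level $j$, at most $2E_j$ virtual edges trip, and there are at most $2z_j^{-120}E_j$ trips of real edges. We write $\Xi_j$ for any bound of the form $\sum_{i\ge j}k_i^{O(1)}E_i$. By \eqref{eq:growth},
\begin{equation}\label{eq:xi}
\Xi_j\,\eta_{j+1}\le z_j^7Q\qquad(j<L).
\end{equation}
Let $N_j$ be the sum, over the $j$-windows, of the number of edges that appear in $G_{jD}$ during the window. So $N_0=m$.

\begin{lemma}\label{lem:count}
For $j<L$ we have $N_{j+1}\le z_j^{-9}N_j+\Xi_j$. Hence $N_j\eta_j\le m\eta_0+z_j^7Q$ for all $j$.
\end{lemma}
\begin{proof}
We claim that an overloaded group $Z$ is touched in its layer later in the step. Suppose not. Then its demands are constant. They are met by the carriers made when it was exposed, and these stay in the next head for the whole step.

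Let $e$ attain the maximum in \eqref{eq:overload}. Put $\psi_v=\ell_eR_v(e)$ on $Z$ and $\psi=0$ elsewhere. By Lemma~\ref{lem:layer} and the bound $\norm{R_v}\le2k\rho(v)$, the difference of $\psi$ across each of these carriers $a$ is $\lesssim$ the length of its walk, which is $\lesssim W_j\ell_a$. Lemma~\ref{lem:step} then gives
\[
\tau_{j+1}\Big|\sum_{v\in Z}d^t_v\psi_v\Big|=\Big|\sum_a\nabla\psi(a)\int i_a\Big|\lesssim W_j\theta_{j+1}.
\]
This contradicts \eqref{eq:overload} if $C_1$ is large. So by Theorem~\ref{thm:precond}(b), level $j$ has at most $\Xi_{j+1}$ overloaded groups, and at most $\Xi_{j+1}$ carriers ever enter the later levels.

A real edge is in level $j+1$ during a window only if it has a debt of level $j$, or it was pushed out or finished paying a later debt in that window. A debt of level $i\ge j$ meets at most $2k_iS_i$ of the $j$-steps, and there are at most $2z_i^{-120}E_i$ such debts. So real edges add at most $\Xi_j$ to $N_{j+1}$.

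For the same reasons, the numbers $x$ in Theorem~\ref{thm:precond}(a) sum to at most $\Xi_j$ over the $j$-steps. The sizes $|G_{jD}|$ sum to at most $S_jN_j$. So there are at most $z_j^{-9}N_j+\Xi_j$ links. The second claim follows by induction from \eqref{eq:xi}.
\end{proof}

\begin{lemma}[Energy]\label{lem:energy}
$Q\le z_0^{121}m\eta_0$.
\end{lemma}
\begin{proof}
By \eqref{eq:interp}, $\ip{R_v}{\nabla\dot x-\hat b}=0$ for every hidden $v$. So in each layer,
\[
\ip{y^t}{\nabla\dot x-\hat b}=\sum_{a\text{ made by layer }t}i_a\big(\nabla\dot x(a)-b_a\big).
\]
Add these identities over $t$. The terms of the layers that are not heads cancel, and what remains on the right is the sum of $u_ep_e$ over the virtual edges in heads. The same sum over the real edges is zero, since their currents form a circulation. Therefore
\[
\sum_ey_e\big(\nabla\dot x(e)-\hat b_e\big)=\sum_eu_ep_e ,
\]
where both sums run over the edges in heads. For one such edge, \eqref{eq:states} gives
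\[
\frac{\bar\alpha\dot\alpha+\bar\sigma\dot\sigma}{\tau_j}
=y(\nabla\dot x-\hat b)-up-\frac{\bar\alpha^2-\bar\alpha\bar\sigma+\bar\sigma^2}{\tau_j^2}+\frac{\bar\alpha q}{\tau_j}.
\]
Summing, we find that at all times
\begin{equation}\label{eq:passive}
\sum_e\frac{\bar\alpha_e\dot\alpha_e+\bar\sigma_e\dot\sigma_e}{\tau_j}\le\sum_e\Big(q_e^2-\frac{\bar\alpha_e^2+\bar\sigma_e^2}{4\tau_j^2}\Big).
\end{equation}

Over one step, the energy of an edge increases by at most the integral of its term on the left, plus the \emph{defect}
\[
\big((\alpha_e^{\mathrm{end}}-\bar\alpha_e)^2+(\sigma_e^{\mathrm{end}}-\bar\sigma_e)^2\big)/(2\tau_j).
\]
Energy starts at zero, is never negative, and is not created when edges are added or removed. So $Q$ is at most the integral of the right side of \eqref{eq:passive}, plus the defects, plus the effect of the corrections. We bound these in turn.

\emph{Drive.} A debt $B$ of level $j$ comes from a trip of energy at least $B^2/(4\tau_j)$. The square of its rate of payment has integral at most $B^2/(k_j\tau_j)$. An edge has at most one debt per level, so $\sum_e\int q_e^2\le O(L)(m\Theta_0^2+Q/k_0)$. The part of the defects due to the drive is smaller still.

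\emph{Voltages.} Let $n_e=\int w_e(y_e-\xi_e^0)$ over the whole step, with $y_e=0$ after a removal. By Lemma~\ref{lem:step}, the rest of the defect is
\[
\lesssim\big(S_j^{-1.34}\hat\theta_e^2+n_e^2\big)/\tau_j,\qquad\text{where }\hat\theta_e^2=O(\theta_j^2+\bar\alpha_e^2+\bar\sigma_e^2).
\]
If the edge completes the step, the terms in $\bar\alpha_e$ and $\bar\sigma_e$ are absorbed by the negative term of \eqref{eq:passive}, whose integral is $(\bar\alpha_e^2+\bar\sigma_e^2)/(4S_j\tau_j)$. If a real edge is pushed out, they are at most $z_j^{-13}\eta_j$, and we charge this to the trip at a later level that pushed it out. Virtual edges have $\hat\theta_e=\theta_j$. The terms in $\theta_j$, together with the corrections, sum to at most $z_j^{-33}N_j\eta_j$.

\emph{Currents.} In level $L$, $n_e=0$. For $j<L$, the vector $n$ has one term for each virtual edge that level $j$ sends to a later head, and one for each group exposed during the step. By Theorem~\ref{thm:precond}(a), Lemma~\ref{lem:step} and \eqref{eq:overload}, each term has $1$-norm $\lesssim W_j\theta_{j+1}$, and also $|n_e|\lesssim W_j\theta_{j+1}$. Over all steps there are at most $N_{j+1}+\Xi_j$ terms. As $W_j^2\theta_{j+1}^2/\tau_j=z_j^{-60}\eta_{j+1}$, these defects sum to at most $z_j^{-59}(N_{j+1}+\Xi_j)\eta_{j+1}$.

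By Lemma~\ref{lem:count} and \eqref{eq:xi}, we obtain $Q\le O(L)\,m\Theta_0^2+Q/2$. Since $Q$ is finite and $\Theta_0^2=z_0^{120}\eta_0$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:phase}]
By Lemmas~\ref{lem:count} and~\ref{lem:energy} and by \eqref{eq:growth} and \eqref{eq:xi},
\begin{equation}\label{eq:sizes}
N_j+\Xi_j\le3m\,z_0^{421}z_j^{-293}.
\end{equation}
As $z_L\ge M^2$, we have $N_L=0$.

\emph{Correctness.} We argue by induction on time. At the end of each of its steps, $\varphi_e$ equals the sum of the states of $e$, its unpaid debts, and the part of its initial value not yet fed into the drive. Level $j$ contributes at most $4\Theta_j$ to this sum. So $|\varphi_e|\le25\Theta_0$, and $w_e$ needs no clipping. By Lemma~\ref{lem:step}, $f_e$ and $s_e$ change by a factor $1\pm2\theta_j$ within a step, and so stay positive. The correction is $O(\theta_j^2)$, which by \eqref{eq:growth} needs no clipping either. At time $1$ the initial value has been fed in completely, and $|\varphi_e|\le5\Theta_0$.

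\emph{Time.} We skip the $j$-steps in which the levels from $j$ on are empty. All rates are constant between instants, so we store integrals with time stamps. At the end of a step, we compute potentials and integrated currents from the last layer back, in time proportional to the size of the layers and their walks. A repair at level $J$ may need one potential or one integrated current in an unfinished step. We get it by recursing through roots and virtual edges, in time $\lesssim_J1$. By Theorem~\ref{thm:precond} and \eqref{eq:sizes}, the total time is
\[
\sum_jk_j^{O(1)}(S_jN_j+\Xi_j)\le m\,z_0^{O(1)} .
\]

\emph{Precision.} Round to $O(\log M)$ bits the numbers $w_e$, the weights $\lambda$ (keeping their sum equal to $1$), the currents $\bar\alpha_e/(\tau_jw_e)$ and the voltages $w_e\bar\sigma_e/\tau_j$. Compute all other currents and potentials exactly from these. They have $c$ bits, and we add an exact circulation to $f$ and an exact gradient to $s$. All lengths and thresholds are in a polynomial range, so Lemma~\ref{lem:layer} is unaffected. The roundings, and those of the stored states, can be made to change $\bar\alpha_e$, $\bar\sigma_e$ and the corrections by much less than $\theta_j/S_j^2$. Their effect on Lemma~\ref{lem:energy} is then no more than that allowed for the corrections.
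\end{proof}

\section{The Flow Algorithm}

\begin{theorem}[Main]\label{thm:main}
Consider a directed graph with $m$ arcs, whose capacities, costs and demands are integers of absolute value at most $U$. A deterministic algorithm finds an integral minimum-cost flow, or reports that the demands cannot be met, in time $m\log^{O(1)}(mU)$.
\end{theorem}
\begin{proof}
Start from the point in Section~\ref{sec:reductions}. Repeatedly apply Theorem~\ref{thm:phase} and multiply $\mu$ by $1-\Theta_0$, rounding $\mu$ to $O(\log M)$ bits. This changes each $\varphi_e$ by at most $2\Theta_0$, so the theorem applies again. After $O(\log M/\Theta_0)$ phases we have $\mu\le1/(10m)$, and the duality gap $\ip{f}{s}$ is less than $1$.

Round $f$ without raising its cost. Costs are integers, so the result is optimal. It uses a hub arc only if the original demands cannot be met. As $z_0$ and $1/\Theta_0$ are both $\log^{O(1)}M$, the total time is $m\log^{O(1)}M$.
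\end{proof}

Adding an arc of cost $-1$ from the sink to the source gives the same bound for maximum flow, and so for minimum $s$--$t$ cut and maximum bipartite matching.

\end{document}
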